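\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\range}{\mathrm{range}}
\newcommand{\xopt}{x^\star}
\newcommand{\yopt}{y^\star}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{assump}{Assumption}

\title{Empirical Risk Minimization and Linear Programming\\
at the Cost of Conjugate Gradients}
\author{Claude}
\date{Autonomous unpublished manuscript}

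\begin{document}
\maketitle

\begin{abstract}
The conjugate gradient method solves a least-squares problem with an
$n\times d$ data matrix using $O(\min\{n,d\})$ matrix-vector products and
$O(nd)$ further arithmetic operations, however badly the problem is
conditioned. We prove that, up to logarithmic factors, the same budget suffices
for empirical risk minimization of linear predictors with arbitrary convex
losses and separable convex regularizers. Neither smoothness nor strong
convexity is required, and the losses are accessed only through their values.
In particular, a linear program with $n$ variables and $O(n)$ nonzero
coefficients can be solved to high accuracy in $\Ot(n^2)$ arithmetic
operations. Earlier bounds are at least the cost $n^\omega$ of matrix
multiplication. The algorithm combines a primal-dual iteration that adapts one
step size per coordinate, block Krylov linear solves, and piecewise linear
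models of the losses. Like the finite termination of conjugate gradients, the
result concerns exact arithmetic.
\end{abstract}

\section{Introduction}

Many models for classification and regression are fitted by empirical risk
minimization (ERM) over linear predictors. Given a data matrix
$A=[a_1,\ldots,a_n]^T\in\R^{n\times d}$, one solves
\begin{equation}\label{eqn:erm}
  \min_{x\in X}\ \Bigl\{P(x)\eqdef
  \frac1n\sum_{i=1}^n\phi_i(a_i^Tx)+\sum_{j=1}^d g_j(x_j)\Bigr\},
\end{equation}
where the losses $\phi_i$ and the regularizers $g_j$ are convex functions of one
variable and $X$ is a box. Ridge regression, logistic regression, support vector
machines, quantile regression, the Lasso and the elastic net all have this form.
So does linear programming, with linear $g_j$ and absolute-value losses that
penalize the equality constraints. For an unconstrained problem, $X$ is any box
that contains a minimizer.

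We write $m=n+d$ and $r=\min\{n,d\}$, and ask only for a bound on the magnitudes
involved.

\begin{assump}\label{asmp:erm}
A number $W\ge2$ and closed intervals $I_1,\ldots,I_m\subseteq[-W,W]$ are given
such that:
\begin{itemize}\itemsep0pt
\item $X=I_{n+1}\times\cdots\times I_m$, and $a_i^Tx\in I_i$ for all $x\in X$ and $i\le n$;
\item $\phi_i$ is convex and $W$-Lipschitz on $I_i$, and $g_j$ is convex and
$W$-Lipschitz on $I_{n+j}$;
\item the entries of $A$ lie in $[-W,W]$.
\end{itemize}
\end{assump}

Our cost model is the real RAM. The four arithmetic operations, a square root, a
comparison and a uniform random draw from $[0,1]$ each cost one operation. There
is no rounding instruction. A \emph{product} is one multiplication of a vector
by $A$ or $A^T$, that is, one pass over the data. The norm $\|\cdot\|$ is
Euclidean, $\nnz(A)$ is the number of nonzero entries, and $\Ot(\cdot)$ hides a
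fixed power of $\log(mW/\epsilon)$, where $\epsilon$ is the target accuracy.

Earlier methods that solve~\eqref{eqn:erm} to high accuracy fall into three
groups: first-order methods, methods based on dense linear algebra, and Krylov
methods.

First-order methods spend nearly all their time on products. For smooth losses
and a strongly convex regularizer, with condition number $\kappa$, the
primal-dual method of \citet{CP11} takes $O(\sqrt\kappa\log(1/\epsilon))$ passes.
Accelerated randomized methods take $O((1+\sqrt{\kappa/n})\log(1/\epsilon))$
passes \citep{ZX15,AZ17}. \citet{WX17} sought linear convergence without
regularization, without knowledge of the conditioning, and without dual proximal
mappings. They showed that primal-dual methods can draw the required strong
convexity from the data, and they gave heuristics for tuning the step sizes to
it. All these bounds are polynomial in a condition number, and in high dimension
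this is unavoidable \citep{WS16,DEM26}. They say little when the data are nearly
singular, and they do not cover nonsmooth losses.

Methods of the second group depend only logarithmically on the conditioning, but
they maintain dense matrices. Cutting-plane methods use $\Ot(d)$ products and
$\Ot(d^3)$ other operations \citep{LSW15}. For linear programs, interior-point
methods take $\Ot(\sqrt r\,(\nnz(A)+r^2))$ operations \citep{LS15}, or
$\Ot(nd+r^{2.5})$ operations \citep{BLL21}, or about $m^\omega$ operations
\citep{CLS19,JSWZ21}. Here $\omega$ is the exponent of matrix multiplication,
which is not known to equal $2$. Given self-concordant barriers for the losses,
ERM can be solved in about $m^\omega$ operations \citep{LSZ19}, or in
$\Ot(nd+d^6\sqrt n)$ operations when $n\ge d$ \citep{LPT25}. None of these bounds
falls below $r^\omega$, however sparse the data are.

Krylov methods have both advantages, but only for quadratic objectives. The
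conjugate gradient (CG) method \citep{HS52} solves ridge regression with $O(r)$
products and $O(nd)$ other operations, whatever the condition number. Running CG
inside a standard interior-point method multiplies this cost by the number of
Newton steps, which gives $\Ot(n^{2.5})$ operations for sparse problems with
$d=\Theta(n)$. In the more demanding bit model, the exponent $\omega$ has been
beaten for sparse linear systems \citep{PV21} and for sparse $p$-norm regression
\citep{GPV23}.

We show that the cost of CG is enough for every convex loss.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{asmp:erm} hold and let $\epsilon\in(0,1)$. There is a
randomized algorithm that, with probability at least $0.9$, returns $x\in X$
with $P(x)\le\min_XP+\epsilon$. It uses
\[
  \Ot(\min\{n,d\})\ \text{products with $A$ and $A^T$}
  \qquad\text{and}\qquad
  \Ot(nd)\ \text{other operations},
\]
and it evaluates the functions $\phi_i$ and $g_j$ at $\Ot(n+d)$ points in total.
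\end{theorem}

\begin{corollary}\label{cor:lp}
Consider a feasible linear program $\min\{c^Tx: Ax=b,\ x\in X\}$ with optimal
value $\mathrm{OPT}$, where $X\subseteq[-W,W]^d$ is a box and the entries of
$A,b,c$ lie in $[-W,W]$. With probability at least $0.9$, a point $x\in X$ with
$c^Tx\le\mathrm{OPT}+\epsilon$ and $\|Ax-b\|_1\le\epsilon$ can be found in
$\Ot\bigl(r\,(\nnz(A)+m)\bigr)$ operations.
\end{corollary}

To our knowledge, these are the first bounds below $r^\omega$ for general sparse
ERM and for general sparse linear programming. The number of products is optimal
up to logarithmic factors, already for least squares with $n=d$ at
inverse-polynomial accuracy \citep{BHSW20}.

The proof balances two square roots. A block Krylov construction of
\citet{EGG06,EGG07} spends $O(r)$ products on a weighted least-squares matrix,
after which each system with that matrix costs only $O(r/\sqrt m)$ products. We
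can therefore afford $\Ot(\sqrt m)$ systems, provided that they involve only
$\Ot(1)$ different matrices and that little work is done between them.
Sections~\ref{sec:ada} and~\ref{sec:long} give an algorithm of this kind for
$\ell_1$ regression. Section~\ref{sec:loss} reduces~\eqref{eqn:erm} to
logarithmically many $\ell_1$ regressions on the same data.

\section{An adaptive primal-dual algorithm}\label{sec:ada}

We begin with a feasibility problem. Let $\cA\subseteq\R^M$ be an affine
subspace, available through its orthogonal projection $\Pi$. The goal is a point
of $\cA$ whose coordinates are all at least $-1/10$.

\begin{assump}\label{asmp:feas}
A number $R\ge6$ is given, and there is an $\xopt\in\cA$ with $\xopt\ge0$ and
$\|\xopt\|_1\le R$.
\end{assump}

Problems of this type occur in the projection and rescaling method of
\citet{Chu15}. For $p\in\R^M$, let $p_+\ge0$ and $p_-\ge0$ be its positive and
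negative parts, let $|p|=p_++p_-$, and define
\begin{equation}\label{eqn:Delta}
  \Delta(p)\eqdef\Pi(|p|)-p_+ .
\end{equation}
The update $p\leftarrow p+\Delta(p)$ is the Douglas--Rachford iteration
\citep{LM79,EB92}, a special case of the primal-dual method of \citet{CP11}. Its
primal variable is $p_+$ and its dual variable is $p_-$.

When started at $0$, this iteration maintains
$\|p\|^2\le2\langle\xopt,p\rangle$. After $T$ steps, the average of the points
$\Pi(|p|)$ violates nonnegativity by at most $\|p\|_\infty/T$, so $O(R)$ steps
suffice. The same inequality shows that large coordinates are rare: while
$\|p\|_\infty\le\theta$, at most $2R/\theta$ coordinates can have magnitude
$\theta$.

Algorithm~\ref{alg:ada} uses this observation with $\theta=\sqrt R$. A coordinate
that reaches the threshold is reset, its step size $\rho_i$ is doubled, and from
then on it is updated implicitly. Separate treatment of a few heavy coordinates
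goes back at least to the width reduction of \citet{CKM11}. Learning a small
part of a matrix in order to save products is the theme of \citet{KOS25}.

\begin{algorithm}[t]
\caption{Adaptive Douglas--Rachford}\label{alg:ada}
\begin{algorithmic}[1]
\REQUIRE projection $\Pi$ and bound $R$
\STATE $\theta=\sqrt R$, \quad $\xi=0$, \quad $\rho=\one$
\FOR{$t=1,2,\ldots$}
\STATE $J=\{i:\rho_i>1\}$
\STATE\label{line:implicit} find $p$ with $p_i=\xi_i$ for $i\notin J$ and
 $\sum_{i\in J}\bigl(p_i-\rho_i(\xi_i+\Delta_i(p))\bigr)^2\le1$
\STATE $x^{(t)}=\Pi(|p|)$, \quad $\Delta^{(t)}=x^{(t)}-p_+$
\STATE $\alpha_t=\max\{\alpha\in(0,1]:\|\xi+\alpha\Delta^{(t)}\|_\infty\le\theta\}$
\STATE\label{line:move} $\xi\leftarrow\xi+\alpha_t\Delta^{(t)}$
\STATE\label{line:double} for every $i$ with $|\xi_i|=\theta$, set
 $\xi_i\leftarrow0$ and $\rho_i\leftarrow2\rho_i$
\STATE $\ell=1+\log_2\max_i\rho_i$, \quad $\Gamma=\sum_{j\le t}\alpha_j$
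\IF{$\Gamma\ge10\,\theta\ell$}
\RETURN $\Gamma^{-1}\sum_{j\le t}\alpha_jx^{(j)}$
\ENDIF
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:ada}
Under Assumption~\ref{asmp:feas}, for any admissible choices in
line~\ref{line:implicit}, Algorithm~\ref{alg:ada} stops after $O(\sqrt R\log R)$
iterations and returns $x\in\cA$ with $x\ge-\frac1{10}\one$. At all times,
$\sum_{i\in J}\rho_i=O(\sqrt R\log R)$.
\end{theorem}

Appendices~\ref{app:basic} and~\ref{app:ada} contain the proof.

\subsection{Randomized solution of the implicit step}

Line~\ref{line:implicit} reduces to a quadratic program with $|J|$ nonnegative
variables, whose Hessian lies between $\diag(1/(3\rho_i))$ and $\diag(\rho_i)$.
Theorem~\ref{thm:ada} bounds the sum of the $\rho_i$ over $J$, and this sum is
what governs accelerated coordinate descent with nonuniform sampling
\citep{FR15,QR16,AQRY16}. As a result, the implicit step takes time nearly linear
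in $M+R$ (proof in Appendix~\ref{app:inner}).

\begin{lemma}\label{lem:inner}
Under Assumption~\ref{asmp:feas}, line~\ref{line:implicit} always has a
solution. Algorithm~\ref{alg:ada} can be implemented with $O(\sqrt R\log R)$
evaluations of $\Pi$ and, in expectation, $\sqrt R\,(M+R)\log^{O(1)}(MR)$ other
operations.
\end{lemma}

\section{A long-step algorithm for $\ell_1$ regression}\label{sec:long}

Next we minimize $\|Cx-b\|_1$ over $\R^d$, where $C\in\R^{N_0\times d}$ has full
column rank. Put $N=2N_0$. We call $(u,s)\in\R^N\times\R^N$ a \emph{feasible
pair} if $u>0$, $s>0$ and, for some $x$ and $y$,
\begin{equation}\label{eqn:pair}
  u=(u',u''),\quad u'-u''=Cx-b,
  \qquad s=(\one-y,\one+y),\quad C^Ty=0 .
\end{equation}
The equations confine $u$ to a translate of
$\cL=\{(w',w''):w'-w''\in\range(C)\}$, and $s$ to a translate of
$\cL^\perp=\{(-y,y):C^Ty=0\}$. A feasible pair is \emph{balanced} if
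$u_is_i\ge u^Ts/(25N)$ for all $i$. This is the usual wide neighborhood of the
central path \citep{KMY89}.

Given a balanced pair, we apply the standard primal-dual scaling
\begin{equation}\label{eqn:scaling}
  \nu=u^Ts/N,\qquad D=\diag\bigl(\sqrt{u_i/s_i}\bigr),\qquad
  v=D^{-1}u/\sqrt\nu=Ds/\sqrt\nu ,
\end{equation}
and let $Q$ be the orthogonal projector onto $D^{-1}\cL$. Instead of a Newton
direction, Algorithm~\ref{alg:long} looks for a nearly nonnegative point of
\begin{equation}\label{eqn:lifted}
  \cA=\Bigl\{\bigl(v+Qh,\ v+(I-Q)h,\ 2v+h-\one\bigr):\
  h\in\R^N,\ v^Th=-\tfrac34N\Bigr\}\subseteq\R^{3N}.
\end{equation}
The first two blocks keep the next pair positive, the third keeps it balanced,
and the constraint on $v^Th$ fixes the decrease of the duality gap.

\begin{algorithm}[t]
\caption{Long-step $\ell_1$ regression}\label{alg:long}
\begin{algorithmic}[1]
\REQUIRE matrix $C$, vector $b$, accuracy $\delta\in(0,1)$
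\STATE $\nu_0=\max\{1,\|b\|_\infty\}$, \quad
 $u=(\nu_0\one-b/2,\ \nu_0\one+b/2)$, \quad $s=\one$
\WHILE{$u^Ts>\delta$}
\STATE define $\nu$, $D$, $v$, $Q$ and $\cA$ by~\eqref{eqn:scaling} and~\eqref{eqn:lifted}
\STATE run Algorithm~\ref{alg:ada} on $\cA$ with $R=13N$, and read $h$ from the
 third block of its output
\STATE $u\leftarrow u+\frac12\sqrt\nu\,DQh$, \quad
 $s\leftarrow s+\frac12\sqrt\nu\,D^{-1}(I-Q)h$
\ENDWHILE
\RETURN the vector $x$ with $Cx=u'-u''+b$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:long}
Algorithm~\ref{alg:long} stops after $O(\log(N\nu_0/\delta))$ iterations and
returns a minimizer of $\|Cx-b\|_1$ up to additive error $\delta$. Each iteration
solves $O(\sqrt N\log N)$ linear systems with one matrix $C^T\Omega C$, where
$\Omega$ is positive and diagonal. It also performs $O(\sqrt N\log N)$
multiplications by $C$ and $C^T$ and, in expectation, $N^{3/2}\log^{O(1)}N$ other
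operations.
\end{theorem}

The proof is in Appendix~\ref{app:long}.

\subsection{Sharing Krylov information between linear systems}

Forming and factoring $C^T\Omega C$ would be too expensive, and so would a
separate run of CG for each right-hand side. The next lemma gives an
intermediate option. It is the efficient block projection of
\citet{EGG06,EGG07}, specialized to positive definite matrices. We include a
proof in Appendix~\ref{app:krylov}.

\begin{lemma}\label{lem:krylov}
Let $B\in\R^{r\times r}$ be symmetric positive definite and let
$\beta\in\{1,\ldots,r\}$. There is a randomized preprocessing step that uses
$O(r)$ multiplications of a vector by $B$ and $O(r^2+\beta^2r\log^2(2r))$ other
operations. With probability one, it allows every later system with matrix $B$
to be solved exactly with $O(r/\beta)$ multiplications by $B$ and
$O(r^2/\beta+\beta r\log(2r))$ other operations.
\end{lemma}

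\section{Algorithm for general convex losses}\label{sec:loss}

We now return to~\eqref{eqn:erm}. Write $P(x)=\sum_{i=1}^mf_i(\bar a_i^Tx)$, where
$(f_i,\bar a_i)=(\phi_i/n,a_i)$ for $i\le n$ and
$(f_{n+j},\bar a_{n+j})=(g_j,e_j)$ for $j\le d$. Given $x\in X$ and $\eta>0$, take
as nodes in $I_i$ its two endpoints, the point $\bar a_i^Tx$, and those of the
points
\begin{equation}\label{eqn:nodes}
  \bar a_i^Tx\pm2^j\eta,\qquad j=0,1,2,\ldots,
\end{equation}
that lie in $I_i$. Let $\hat f_i$ be the piecewise linear interpolant of $f_i$ at
these nodes, and define the model
$\hat P_x(z)=\sum_i\hat f_i(\bar a_i^Tz)$ for $z\in X$. No derivative, conjugate
or proximal mapping is needed to build it.

Refining piecewise linear models is a classical approach to separable convex
programs. \citet{HS90} use uniform grids, and their bounds depend on the
subdeterminants of the matrix. With geometric spacing, one model halves the
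optimality gap for every matrix. The argument is in the spirit of iterative
refinement \citep{AKPS19,AKM21}.

\begin{lemma}\label{lem:model}
For all $x,z\in X$,
\[
  P(z)\le\hat P_x(z)
  \qquad\text{and}\qquad
  \hat P_x\Bigl(\frac{x+z}2\Bigr)\le\frac{P(x)+P(z)}2+mW\eta .
\]
\end{lemma}

\begin{proof}
Since $f_i$ is convex and $W$-Lipschitz, so is $\hat f_i$, and $\hat f_i\ge f_i$.
This gives the first inequality. For the second, let $t_0=\bar a_i^Tx$,
$t_1=\bar a_i^Tz$ and $\bar t=(t_0+t_1)/2$.

If $|t_1-t_0|\ge\eta$, then some $2^j\eta$ lies in
$[\,|t_1-t_0|/2,\ |t_1-t_0|\,]$, so there is a node $t'$ between $\bar t$ and
$t_1$. At $\bar t$, the convex function $\hat f_i$ lies below the chord of $f_i$
from $t_0$ to $t'$, and that chord lies below the chord from $t_0$ to $t_1$.
Hence $\hat f_i(\bar t)\le(f_i(t_0)+f_i(t_1))/2$.

If $|t_1-t_0|<\eta$, then both sides of this last inequality are within $W\eta/2$
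of $f_i(t_0)$, so it holds up to $W\eta$. Summing over $i$ proves the claim.
\end{proof}

\begin{algorithm}[t]
\caption{ERM by piecewise linear models}\label{alg:erm}
\begin{algorithmic}[1]
\REQUIRE accuracy $\epsilon$ and a point $x\in X$
\STATE $\eta=\epsilon/(8mW)$
\FOR{$t=1,\ldots,\lceil\log_2(4mW^2/\epsilon)\rceil$}
\STATE\label{line:model} find $z\in X$ with $\hat P_x(z)\le\min_X\hat P_x+\epsilon/8$
\STATE $x\leftarrow z$
\ENDFOR
\RETURN $x$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:erm}
Under Assumption~\ref{asmp:erm}, Algorithm~\ref{alg:erm} returns $x\in X$ with
$P(x)\le\min_XP+\epsilon$. Line~\ref{line:model} reduces, with one product and
$\Ot(m)$ function evaluations and other operations, to minimizing $\|Cx-b\|_1$ up
to error $\epsilon/8$. The matrix $C$ has $O(m\log(mW/\epsilon))$ rows. Each row
is a known multiple of some $\bar a_i^T$, and a nonzero multiple of each $e_j^T$
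is among them. The entries of $C$ and $b$ are at most $mW^3$ in magnitude.
\end{theorem}

We prove Theorem~\ref{thm:erm} in Appendix~\ref{app:erm}.
Appendix~\ref{app:main} then derives Theorem~\ref{thm:main}. If $m\le r^2$, the
regressions are solved by Algorithm~\ref{alg:long} and Lemma~\ref{lem:krylov}
with $\beta=\lceil\sqrt m\,\rceil$, and no fast matrix multiplication is used. If
$m>r^2$, the matrix is so tall or so wide that a known dense solver already fits
the budget. Some special cases show what the bound gives.

\paragraph{The case of sparse data.}
A product costs $O(\nnz(A)+m)$ operations, so the total is
$\Ot(r(\nnz(A)+m))$. With $d=\Theta(n)$ and polylogarithmically many nonzeros per
sample, support vector machines, the Lasso and logistic regression are all solved
in $\Ot(n^2)$ operations. For $d=\Theta(n)$, the bound is polynomially below
$n^\omega$ whenever $\nnz(A)+n$ is polynomially below $n^{\omega-1}$. It gives no
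improvement for dense unstructured data.

\paragraph{The case of fast transforms.}
Only products with $A$ and $A^T$ are used. The total is therefore $\Ot(nd)$ for
dense matrices that can be applied in $\Ot(m)$ operations, such as Toeplitz
matrices and subsampled Fourier or Hadamard matrices. Basis pursuit with such
measurements is an example.

\paragraph{The case of weak strong convexity.}
Suppose that $P$ is strongly convex, because of the regularizer or because of the
data as in \citet{WX17}. The modulus then matters only through the size of a box
that contains the minimizer. It enters the cost logarithmically, so a very crude
lower estimate is enough.

\section{Conclusions}

In exact arithmetic, ERM of linear predictors with arbitrary convex losses can
be solved within the worst-case budget of CG for the squared loss, up to
logarithmic factors. This brings sparse linear programming down to a nearly
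quadratic number of operations.

The Krylov matrices in Lemma~\ref{lem:krylov} can be extremely ill conditioned.
We make no claim about bit complexity or floating-point behavior, and we report
no experiments. It remains open whether a comparable bound holds with
polylogarithmic precision, whether the memory can be reduced to the $O(n+d)$
numbers that CG stores, and whether the result extends to losses of several
predictions, as in multiclass classification.

\clearpage
\appendix

\noindent
Appendix~\ref{app:basic} establishes the inequality behind
Algorithm~\ref{alg:ada}. Appendices~\ref{app:ada} to~\ref{app:erm} prove the
statements of Sections~\ref{sec:ada} to~\ref{sec:loss} in order, and
Appendix~\ref{app:main} combines them. Two results are quoted without proof. They
are stated as Facts~\ref{fact:toeplitz} and~\ref{fact:tall}.

\section{A basic lemma}\label{app:basic}

\begin{lemma}\label{lem:basic}
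Let $\xopt\in\cA$ and $\xopt\ge0$. For every $p\in\R^M$, the vector
$\Delta=\Delta(p)$ in~\eqref{eqn:Delta} satisfies
\[
  \langle p,\Delta\rangle+\|\Delta\|^2\le\langle\xopt,\Delta\rangle .
\]
\end{lemma}

\begin{proof}
Let $x=\Pi(|p|)=p_++\Delta$ and $s=|p|-x=p_--\Delta$. The vector $s$ is normal to
$\cA$, so $\langle s,x\rangle=\langle s,\xopt\rangle$. Since
$\langle p_-,p_+\rangle=0$, the left side equals
$-\langle p,\Delta\rangle-\|\Delta\|^2$. Since $p_-\ge0$ and $\xopt\ge0$, the
right side is at least $-\langle\xopt,\Delta\rangle$.
\end{proof}

\section{Proof of Theorem~\ref{thm:ada}}\label{app:ada}

Every iteration starts with $\|\xi\|_\infty<\theta$, so $\alpha_t$ is well
defined. Consider the potential
\[
  \Phi=\frac12\sum_{i=1}^M\rho_i\xi_i^2+\frac{\theta^2}2\sum_{i=1}^M(\rho_i-1),
\]
which is initially zero. Line~\ref{line:double} does not change $\Phi$: a
coordinate with old step size $\rho_i$ contributes $\theta^2(2\rho_i-1)/2$ both
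before and after it is reset.

Write $\Delta=\Delta^{(t)}$. Since $\alpha_t\le1$, line~\ref{line:move} increases
$\Phi$ by
\[
  \alpha_t\sum_i\rho_i\Delta_i\Bigl(\xi_i+\frac{\alpha_t}2\Delta_i\Bigr)
  \le\alpha_t\sum_i\rho_i\Delta_i(\xi_i+\Delta_i).
\]
For $i\notin J$, the summand on the right equals $p_i\Delta_i+\Delta_i^2$. For
$i\in J$, put $\zeta_i=p_i-\rho_i(\xi_i+\Delta_i)$. The summand is then
\[
  \Delta_i(p_i-\zeta_i)\le p_i\Delta_i+\Delta_i^2+\zeta_i^2/4 .
\]
Line~\ref{line:implicit} guarantees $\sum_{i\in J}\zeta_i^2\le1$. By
Lemma~\ref{lem:basic}, the increase of $\Phi$ is at most
$\alpha_t(\langle\xopt,\Delta^{(t)}\rangle+1/4)$. At the end of iteration $t$ we
therefore have
\begin{equation}\label{eqn:Phi}
  \Phi\le\langle\xopt,\sigma\rangle+\Gamma/4,
  \qquad\text{where }\sigma=\sum_{j\le t}\alpha_j\Delta^{(j)} .
\end{equation}

The number $\sigma_i$ is the sum of the current $\xi_i$ and of $\log_2\rho_i$
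terms $\pm\theta$, one for each reset. Hence
\begin{equation}\label{eqn:sigma}
  \|\sigma\|_\infty\le\theta\ell .
\end{equation}
The algorithm did not stop earlier and $\ell$ never decreases, so
$\Gamma\le10\theta\ell+1\le11\theta\ell$. Combining these bounds
with~\eqref{eqn:Phi}, $\|\xopt\|_1\le R$ and $\theta^2=R\ge6$ gives
\begin{equation}\label{eqn:rho}
  \sum_i(\rho_i-1)\le\frac{2\Phi}{\theta^2}
  \le\theta\ell\Bigl(2+\frac{11}{2R}\Bigr)\le3\theta\ell .
\end{equation}
In particular $2^{\ell-1}\le1+3\theta\ell$, which forces $\ell=O(\log R)$. Since
$\rho_i\ge2$ on $J$, we also obtain
$\sum_{i\in J}\rho_i\le6\theta\ell=O(\sqrt R\log R)$.

At most $\Gamma\le11\theta\ell$ of the first $t$ iterations have $\alpha_j=1$.
Each of the others doubles a step size, and by~\eqref{eqn:rho} there are at most
$3\theta\ell$ doublings. Thus $t\le14\theta\ell=O(\sqrt R\log R)$.

The output is a convex combination of points of $\cA$. Since
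$x^{(j)}\ge\Delta^{(j)}$ for all $j$, it is at least $\sigma/\Gamma$
coordinatewise. By~\eqref{eqn:sigma} and the stopping rule, each coordinate is at
least $-1/10$. \qed

\section{Proof of Lemma~\ref{lem:inner}}\label{app:inner}

If $J$ is empty, take $p=\xi$. Otherwise let $S=\sum_{i\in J}\rho_i$. The bounds
of Appendix~\ref{app:ada} apply to the iterations completed so far, so
$|J|\le S=O(\sqrt R\log R)$.

\paragraph{Reduction to a quadratic program.}
Let $\Pi_0$ be the linear part of $\Pi$, which is an orthogonal projector, and let
$\Pi_J$ be its principal submatrix on $J$. Then $0\preceq\Pi_J\preceq I$. Let
$p^0$ equal $\xi$ outside $J$ and $0$ on $J$, and put
\[
  c=\xi_J+\bigl(\Pi(|p^0|)\bigr)_J,\qquad E=\diag(1/\rho_i)_{i\in J}.
\]
In terms of the unknown $q=p_J$, line~\ref{line:implicit} asks for
$\|\zeta(q)\|\le1$, where
\[
  \zeta(q)=q-E^{-1}\bigl(c+\Pi_J|q|-q_+\bigr).
\]
Define $G=(E+\Pi_J)^{-1}$, $F=I+2E$ and
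\[
  f(y)=\tfrac12y^T(G-F^{-1})y-(Gc)^Ty,
  \qquad q(y)=F^{-1}y-\nabla f(y).
\]
We have $(E+I)^{-1}\preceq G\preceq E^{-1}$. For $\rho_i\ge2$,
\[
  \frac{\rho_i}{\rho_i+1}-\frac{\rho_i}{\rho_i+2}
  =\frac{\rho_i}{(\rho_i+1)(\rho_i+2)}\ge\frac1{3\rho_i},
\]
and therefore
\begin{equation}\label{eqn:hess}
  \tfrac13E\preceq\nabla^2f\preceq E^{-1}.
\end{equation}

Let $\yopt$ minimize $f$ over $y\ge0$, and let $f^\star=f(\yopt)$. The vectors
$F^{-1}\yopt$ and $\nabla f(\yopt)$ are nonnegative and have disjoint supports.
They are thus the positive and negative parts of $q=q(\yopt)$, and their sum is
$|q|=G(\yopt-c)$. Multiplying by $G^{-1}$ gives
\[
  (E+\Pi_J)|q|=(I+2E)q_+-c .
\]
As $2q_+-|q|=q$, this says that $\zeta(q(\yopt))=0$. In particular,
line~\ref{line:implicit} has a solution.

The map $\zeta$ is $3S$-Lipschitz and the map $y\mapsto q(y)$ is $2S$-Lipschitz.
By~\eqref{eqn:hess} and the optimality of $\yopt$, every $y\ge0$ satisfies
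\begin{equation}\label{eqn:growth}
  \sum_{i\in J}\frac{(y_i-\yopt_i)^2}{\rho_i}\le6\,(f(y)-f^\star),
  \qquad\text{hence}\qquad
  \|\zeta(q(y))\|^2\le216\,S^5(f(y)-f^\star).
\end{equation}
Also, $f(0)-f^\star\le\frac32S\|Gc\|^2\le\frac32S^3\|c\|^2$. Because $\Pi$ is
nonexpansive and fixes $\xopt$, we have
$\|c\|\le2\|\xi\|+2\|\xopt\|\le2\sqrt{MR}+2R$. It therefore suffices to start from
$y=0$ and reduce the gap $f(y)-f^\star$ by a factor polynomial in $MR$.

\paragraph{Halving the gap.}
We use accelerated coordinate descent with arbitrary sampling \citep{FR15,QR16}
and give the short analysis for this case. Let $\pi_i=\rho_i/S$ and
$\tau_t=2/(t+2S)$, so that $\tau_t\le\pi_i$ for all $t\ge0$. Start from $z=y\ge0$.
Step $t$ draws $i\in J$ with probability $\pi_i$ and sets
\[
  w=(1-\tau_t)y+\tau_tz,\qquad
  z^+_i=\Bigl(z_i-\frac{\nabla_if(w)}{\tau_tS}\Bigr)_+,\qquad
  y^+=w+\frac{\tau_t}{\pi_i}(z_i^+-z_i)e_i .
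\]
The other coordinates of $z$ are unchanged. Given $G$ and $Gc$, a step costs
$O(|J|)$ operations.

The iterates stay nonnegative. To see this, we show that
$w_j\ge(\tau_t/\pi_j)z_j$ for all $j$ at step $t$. This holds at $t=0$. If it
holds at step $t$, then $y_j^+\ge(\tau_t/\pi_j)z_j^+\ge0$ for all $j$, and the
next value of $w_j$ is at least
\[
  \Bigl((1-\tau_{t+1})\frac{\tau_t}{\pi_j}+\tau_{t+1}\Bigr)z_j^+
  \ge\frac{\tau_{t+1}}{\pi_j}(1-\tau_{t+1}+\pi_j)z_j^+
  \ge\frac{\tau_{t+1}}{\pi_j}z_j^+ .
\]

Write $\tau=\tau_t$ and $\tilde z=(z-\nabla f(w)/(\tau S))_+$. By~\eqref{eqn:hess}
we have $\nabla^2_{ii}f\le\rho_i$. Taking the expectation over $i$ gives
\begin{align*}
  \E f(y^+)
  &\le f(w)+\tau\langle\nabla f(w),\tilde z-z\rangle
     +\frac{\tau^2S}2\|\tilde z-z\|^2\\
  &\le f(w)+\tau\langle\nabla f(w),\yopt-z\rangle
     +\frac{\tau^2S}2\bigl(\|\yopt-z\|^2-\|\yopt-\tilde z\|^2\bigr).
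\end{align*}
The second inequality holds because $\tilde z$ minimizes the first right-hand
side, a $\tau^2S$-strongly convex function, over the nonnegative orthant. Since
$\tau(\yopt-z)=(1-\tau)y+\tau\yopt-w$, convexity bounds the first two terms of the
last line by $(1-\tau)f(y)+\tau f^\star$. With
$\Psi(z)=\frac{S^2}2\sum_j(z_j-\yopt_j)^2/\rho_j$, the remaining term equals
$\tau^2(\Psi(z)-\E\Psi(z^+))$. Hence
\[
  \E\Bigl[\frac{f(y^+)-f^\star}{\tau_t^2}+\Psi(z^+)\Bigr]
  \le\frac{1-\tau_t}{\tau_t^2}\,(f(y)-f^\star)+\Psi(z).
\]
These inequalities telescope, because $(1-\tau_t)/\tau_t^2\le1/\tau_{t-1}^2$.
By~\eqref{eqn:growth}, the right side at $t=0$ is at most $4S^2$ times the initial
gap. As $\tau_{4S}=1/(3S)$, a run of $4S+1$ steps multiplies the expected gap by
at most $4/9$.

\paragraph{Total cost.}
We restart after each run and stop once $\|\zeta(q(y))\|\le1$. A run and its test
cost $O(S^2)$ operations. By~\eqref{eqn:growth} and Markov's inequality, the
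expected number of runs is $O(\log(MR))$.

The matrices $\Pi_J$ and $G$ are kept between iterations of
Algorithm~\ref{alg:ada}. When $i$ enters $J$, we compute
$\Pi_0e_i=\Pi(e_i)-\Pi(0)$ and extend $G$ by the block inversion formula. When
$\rho_i$ doubles for some $i\in J$, we update $G$ by the Sherman--Morrison
formula. There are $O(\sqrt R\log R)$ such events, and each costs $O(M+S^2)$
operations. Each of the $O(\sqrt R\log R)$ iterations also needs two evaluations
of $\Pi$, for $c$ and for $x^{(t)}$, and $O(M)$ operations on vectors. Adding
these costs proves the lemma. \qed

\section{Proof of Theorem~\ref{thm:long}}\label{app:long}

The initial pair is feasible with $x=0$ and $y=0$. It has $u^Ts=N\nu_0$ and
$u_is_i\ge\nu_0/2$, so it is balanced. We show that an iteration maps a balanced
pair to a balanced pair and multiplies $u^Ts$ by $5/8$. In the
scaling~\eqref{eqn:scaling} we have $\|v\|^2=N$ and $v\ge\frac15\one$. Let
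$\tilde\cL=D^{-1}\cL$, so that $\tilde\cL^\perp=D\cL^\perp$.

\paragraph{Assumption~\ref{asmp:feas} holds.}
Since $v>0$, the function $v^Tw-\frac14\sum_i\log w_i$ attains its minimum over
the positive points of $v+\tilde\cL$, say at $u^\star$. Put
$s_i^\star=1/(4u_i^\star)$. The optimality condition says that
$s^\star\in v+\tilde\cL^\perp$. Expanding $(u^\star-v)^T(s^\star-v)=0$ gives
\[
  v^T(u^\star+s^\star)=\tfrac54N .
\]
Thus $h^\star=u^\star+s^\star-2v$ satisfies $v^Th^\star=-\frac34N$, and the
corresponding point of $\cA$ is $(u^\star,s^\star,u^\star+s^\star-\one)$. It is
nonnegative, because $u_i^\star+s_i^\star\ge2\sqrt{u_i^\star s_i^\star}=1$. Its
$\ell_1$ norm is at most
$2\cdot\one^T(u^\star+s^\star)\le10\,v^T(u^\star+s^\star)\le13N$.

\paragraph{The new pair is balanced.}
In scaled coordinates the new pair is $\tilde u=v+\frac12Qh$ and
$\tilde s=v+\frac12(I-Q)h$, so the linear constraints in~\eqref{eqn:pair} are
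preserved. By Theorem~\ref{thm:ada}, all three blocks in~\eqref{eqn:lifted} are at
least $-1/10$. For every $i$ this gives
\[
  \tilde u_i,\ \tilde s_i\ge\frac12\Bigl(\frac15-\frac1{10}\Bigr)=\frac1{20},
  \qquad
  \tilde u_i+\tilde s_i=v_i+\frac{2v_i+h_i}2\ge\frac15+\frac9{20}=\frac{13}{20}.
\]
It follows that $\tilde u_i\tilde s_i\ge\frac1{20}\cdot\frac{12}{20}=\frac3{100}$.
Since $Qh$ and $(I-Q)h$ are orthogonal,
$\tilde u^T\tilde s=N+\frac12v^Th=\frac58N$. The new pair is balanced because
$\frac3{100}\ge\frac1{25}\cdot\frac58$.

\paragraph{Accuracy.}
For a feasible pair, $\|Cx-b\|_1\le\one^Tu$ and $u^Ts=\one^Tu+b^Ty$. Since
$\|y\|_\infty\le1$, every $z\in\R^d$ satisfies
$\|Cz-b\|_1\ge y^T(Cz-b)=-b^Ty$. The error of $x$ is therefore at most $u^Ts$,
which is at most $\delta$ after $\lceil\log_{8/5}(N\nu_0/\delta)\rceil$ iterations.

\paragraph{Cost.}
The map $h\mapsto(Qh,(I-Q)h,h)$ multiplies all norms by $\sqrt2$. To project a
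point onto $\cA$, subtract $(v,v,2v-\one)$ and call the result $(w_1,w_2,w_3)$.
The projection corresponds to the vector $h$ obtained by projecting
$\frac12(Q(w_1-w_2)+w_2+w_3)$ onto the hyperplane $v^Th=-\frac34N$. One evaluation
of $\Pi$ thus takes two applications of $Q$ and $O(N)$ operations.

To apply $Q$ to a vector $a$, write $Da=(a',a'')$ and $D=\diag(D',D'')$. Then
$Qa=D^{-1}(w',w'')$, where $(w',w'',x)$ minimizes
\[
  \sum_{i=1}^{N_0}\Bigl(\frac{(w_i'-a_i')^2}{(D'_{ii})^2}
   +\frac{(w_i''-a_i'')^2}{(D''_{ii})^2}\Bigr)
  \qquad\text{subject to } w'-w''=Cx .
\]
For fixed $x$, the minimizers $w_i',w_i''$ are explicit, and the minimum is
$\sum_i\Omega_{ii}((Cx)_i-a_i'+a_i'')^2$ with
$\Omega_{ii}=1/((D'_{ii})^2+(D''_{ii})^2)$. So $x$ solves
$C^T\Omega Cx=C^T\Omega(a'-a'')$. The final output is recovered by one more system
with the matrix of the last iteration. Lemma~\ref{lem:inner} with $M=3N$ and
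$R=13N$ now gives the stated costs. \qed

\section{Proof of Lemma~\ref{lem:krylov}}\label{app:krylov}

We use the classical superfast solver for Toeplitz-like matrices. Let $Z$ be the
square matrix with ones on the first subdiagonal and zeros elsewhere.

\begin{fact}[\citealp{Mor80,BA80}; see {\citealp[Chapter~5]{Pan01}}]
\label{fact:toeplitz}
Let $T\in\R^{r\times r}$ be nonsingular and given by matrices
$U_1,U_2\in\R^{r\times\gamma}$ with $T-ZTZ^T=U_1U_2^T$. After
$O(\gamma^2r\log^2(2r))$ operations, each system with matrix $T$ can be solved in
$O(\gamma r\log(2r))$ operations.
\end{fact}

The underlying recursion needs nonzero leading principal minors. Over the reals
this is ensured by working with $T^TT$, which has displacement rank $O(\gamma)$.

Pad $B$ with an identity block so that $r=k\beta$ for an integer $k$. This at most
doubles $r$. Let $V\in\R^{r\times\beta}$ consist of $k$ copies of $I_\beta$ stacked
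vertically, and define
\[
  \Lambda=\diag(\lambda_1I_\beta,\ldots,\lambda_kI_\beta),\qquad
  \tilde B=\Lambda B\Lambda,\qquad
  K=[\,V,\ \tilde BV,\ \ldots,\ \tilde B^{k-1}V\,]\in\R^{r\times r}.
\]

We claim that $\det K$ is a nonzero polynomial in $\lambda_1,\ldots,\lambda_k$. For
$k=1$ we have $K=I$. For $k>1$, let $\tilde B'$, $V'$ and $K'$ be the corresponding
matrices for the trailing principal submatrix of $B$ with $k-1$ blocks. That
submatrix is positive definite. Setting $\lambda_1=0$ gives
\[
  K=\begin{bmatrix}I_\beta&0\\ V'&\tilde B'K'\end{bmatrix},
  \qquad \det K=\det\tilde B'\cdot\det K',
\]
which is a nonzero polynomial by induction. If the $\lambda_i$ are drawn
independently and uniformly from $[1,2]$, then $K$ is invertible with probability
one. In that case
\begin{equation}\label{eqn:inverse}
  B^{-1}=\Lambda KH^{-1}K^T\Lambda,\qquad\text{where } H=K^T\tilde BK .
\end{equation}

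\paragraph{Preprocessing.}
Block $(i,j)$ of $H$ is $V^T\tilde B^{i+j+1}V$, for $0\le i,j<k$. Computing the
$2k-1$ distinct blocks takes $(2k-1)\beta=O(r)$ multiplications by $B$. It takes
$O(r^2)$ other operations, since $V^T$ and $\Lambda$ are applied to a vector in
$O(r)$ operations.

Reverse the order of the block columns of $H$, and then group rows and columns by
their position within a block. The resulting matrix $T$ is a $\beta\times\beta$
array of $k\times k$ Toeplitz matrices. Hence $T-ZTZ^T$ vanishes outside the first
row and the first column of each group, that is, outside $\beta$ rows and $\beta$
columns. A factorization with $\gamma=2\beta$ can be read off in $O(\beta r)$
operations, and we apply Fact~\ref{fact:toeplitz} to it.

\paragraph{Solving a system.}
We evaluate~\eqref{eqn:inverse} from right to left without forming $K$. The blocks
of $K^Tw$ are the vectors $V^T\tilde B^jw$ for $0\le j<k$, and
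$Kz=\sum_j\tilde B^jVz_j$ is computed by Horner's rule. Together these take $O(k)$
multiplications by $B$ and $O(kr)$ other operations. Applying $H^{-1}$ takes
$O(\beta r\log(2r))$ operations. \qed

\section{Proof of Theorem~\ref{thm:erm}}\label{app:erm}

Let $P^\star=\min_XP$. Applying Lemma~\ref{lem:model} with a minimizer of $P$ shows
that the point $z$ found in line~\ref{line:model} satisfies
\[
  P(z)-P^\star\le\tfrac12(P(x)-P^\star)+mW\eta+\tfrac\epsilon8
  =\tfrac12(P(x)-P^\star)+\tfrac\epsilon4 .
\]
The initial gap is at most $2mW^2$. After $t$ iterations it is at most
$2^{-t}\cdot2mW^2+\epsilon/2$, which proves the first claim.

For the reduction, one product gives all the centers $\bar a_i^Tx$. Fix $i$, let
$t_0<\cdots<t_k$ be the nodes of $\hat f_i$, and let
$\sigma_1\le\cdots\le\sigma_k$ be its slopes. Here $k=O(\log(mW/\epsilon))$. (If
$I_i$ is a single point, the term is constant and is dropped.) On $I_i$,
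\[
  \hat f_i(t)=\text{const}+\frac{\sigma_1+\sigma_k}2\,t
  +\sum_{j=1}^{k-1}\frac{\sigma_{j+1}-\sigma_j}2\,|t-t_j| .
\]
Up to a constant, the linear term agrees on $I_i$ with a nonnegative multiple of
$|t-t_0|$ or of $|t-t_k|$. So $\hat f_i$ is a constant plus a nonnegative
combination of the functions $|t-t_j|$, with total weight
$\max\{|\sigma_1|,|\sigma_k|\}\le W$.

Summing over $i$, we find that $\hat P_x$ agrees on $X$, up to a constant, with a
function $\sum_{i,j}c_{ij}|\bar a_i^Tz-t_{ij}|$. This function is defined on all of
$\R^d$ and is $mW^2$-Lipschitz in each coordinate. Write
$I_{n+j}=[\underline x_j,\overline x_j]$ and define $C$ and $b$ by
\[
  \|Cz-b\|_1=\sum_{i,j}c_{ij}|\bar a_i^Tz-t_{ij}|
  +mW^2\sum_{j=1}^d\bigl(|z_j-\underline x_j|+|z_j-\overline x_j|\bigr).
\]
The second sum is constant on $X$, and it contributes slope $2mW^2$ in any
coordinate that is outside its interval. Clipping a point to $X$ therefore does
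not increase $\|Cz-b\|_1$. Consequently, clipping an $(\epsilon/8)$-approximate
minimizer gives a point as required in line~\ref{line:model}. The claims about
the rows and entries of $C$ and $b$ follow from the last display. \qed

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:lp}}\label{app:main}

Algorithm~\ref{alg:erm} has $\Ot(1)$ iterations, and $rm\le2nd$. It is therefore
enough to carry out line~\ref{line:model} with $\Ot(r)$ products and $\Ot(rm)$
other operations.

\paragraph{The case $m\le r^2$.}
Apply Algorithm~\ref{alg:long} to the regression of Theorem~\ref{thm:erm}. Then
$N=\Ot(m)$, there are $\Ot(1)$ iterations, and multiplying by $C$ or $C^T$ takes
one product and $O(N)$ operations. The matrix of an iteration has the form
\[
  C^T\Omega C=A^TD_1A+D_2 ,
\]
where $D_1\succeq0$ and $D_2\succ0$ are diagonal and are computed in $O(N)$
operations. If $r=d$, let $B$ be this matrix. If $r=n<d$, let
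$\hat A=D_1^{1/2}A$ and $B=I+\hat AD_2^{-1}\hat A^T$, and use the identity
\[
  (C^T\Omega C)^{-1}=D_2^{-1}-D_2^{-1}\hat A^TB^{-1}\hat AD_2^{-1}.
\]
In both cases $B$ is an $r\times r$ positive definite matrix, and multiplying by
it takes two products and $O(m)$ operations.

Use Lemma~\ref{lem:krylov} with $\beta=\lceil\sqrt m\,\rceil\le r$. By
Theorem~\ref{thm:long}, one iteration of Algorithm~\ref{alg:long} has the
following expected costs.
\begin{center}
\begin{tabular}{lll}
\hline
 & products & other operations\\
\hline
preprocessing of $B$ & $O(r)$ & $\Ot(rm)$\\
$\Ot(\sqrt m)$ linear systems & $\Ot(\sqrt m\cdot r/\sqrt m)$ & $\Ot(\sqrt m\cdot r\sqrt m)$\\
remaining work & $\Ot(\sqrt m)$ & $\Ot(m^{3/2})$\\
\hline
\end{tabular}
\end{center}
Since $\sqrt m\le r$, the totals are $\Ot(r)$ products and $\Ot(rm)$ other
operations. The output is correct with probability one. We abort the whole
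algorithm if its operation count exceeds ten times the bound on its expectation.
By Markov's inequality, this happens with probability at most $0.1$.

\paragraph{The case $m>r^2$.}
We read all of $A$ with $r$ products and use the following result.

\begin{fact}[{\citealp[Theorems~1.1 and~1.2]{BLL21}}]\label{fact:tall}
Let $C\in\R^{N\times r}$, let all input entries be at most $W'\ge1$ in magnitude,
and let $\delta\in(0,1)$. Each of the following tasks can be done with high
probability in $(Nr+r^{2.5})\log^{O(1)}(NW'/\delta)$ operations.
\begin{itemize}\itemsep0pt
\item[(i)] Minimize $\|Cx-b\|_1$ up to additive error $\delta$.
\item[(ii)] For a feasible program $\min\{c^T\lambda:C^T\lambda=b,\ \lambda\in[0,1]^N\}$,
find $\lambda\in[0,1]^N$ with $\|C^T\lambda-b\|_\infty\le\delta$ whose cost exceeds
the optimum by at most $\delta$.
\end{itemize}
\end{fact}

If $r=d$, apply part~(i) to the regression of Theorem~\ref{thm:erm}. If $r=n$, let
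$t_{i0}<t_{i1}<\cdots$ be the nodes of $\hat f_i$. Introduce one variable
$\lambda_{ij}\in[0,1]$ for each segment, and put
$w_i=t_{i0}+\sum_j\lambda_{ij}(t_{ij}-t_{i,j-1})\in I_i$. We minimize
\[
  \sum_{i=1}^m\Bigl(f_i(t_{i0})
   +\sum_j\lambda_{ij}\bigl(f_i(t_{ij})-f_i(t_{i,j-1})\bigr)\Bigr)
\]
subject to the $n$ equations $(w_1,\ldots,w_n)^T=Az$, where
$z=(w_{n+1},\ldots,w_m)^T$. The slopes of $\hat f_i$ are nondecreasing, so for
fixed $w$ the least cost is $\sum_i\hat f_i(w_i)$. The optimal value is therefore
$\min_X\hat P_x$. By part~(ii) and the Lipschitz property, we obtain $z\in X$ with
$\hat P_x(z)\le\min_X\hat P_x+(1+nW)\delta$. We take $\delta=\epsilon/(8(1+nW))$.

In both subcases $N=\Ot(m)$ and $W'$ is polynomial in $mW$, so the cost is
$\Ot(mr+r^{2.5})=\Ot(rm)$. Repeating each call $\Ot(1)$ times and keeping the point
with the least model value brings the total failure probability below $0.1$. This
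proves Theorem~\ref{thm:main}. \qed

\paragraph{Proof of Corollary~\ref{cor:lp}.}
Apply Theorem~\ref{thm:main} to
\[
  P(x)=c^Tx+\frac{2dW^2+1}{\epsilon}\,\|Ax-b\|_1 .
\]
Assumption~\ref{asmp:erm} holds with a bound polynomial in $mW/\epsilon$, and a
product costs $O(\nnz(A)+m)$ operations. The output satisfies
$P(x)\le\mathrm{OPT}+\epsilon$, so $c^Tx\le\mathrm{OPT}+\epsilon$. Since
$\mathrm{OPT}-c^Tx\le2dW^2$ and $\epsilon<1$, it also satisfies
$\|Ax-b\|_1\le\epsilon$. \qed

\end{document}
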